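# Metric rigidity of von Neumann algebras and a linear Kadison–Kastler theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every ε-isometry from the unit ball of a von Neumann algebra to the unit ball of a C\*-algebra is within Cε of a surjective real-linear isometry. No linearity, continuity or common Hilbert space is assumed, and both C and the threshold for ε are universal. Nonlinear approximate \*-isomorphisms are within Cε of \*-isomorphisms. Close von Neumann algebras M, N on one Hilbert space are conjugate by a unitary u with ‖u−1‖ ≤ C d(M,N). In contrast, there are arbitrarily close separable C\*-algebras that are not isomorphic.

## 1. Introduction

Write $X_1$ for the closed unit ball of a Banach space $X$. The Kadison–Kastler distance $d(A,B)$ between C\*-algebras on one Hilbert space is the Hausdorff distance between $A_1$ and $B_1$ [KK].

### Previous results

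Kadison and Kastler conjectured that close von Neumann algebras are conjugate by a unitary close to $1$. Christensen, Johnson and Raeburn–Taylor proved this for amenable algebras [Ch, Jo, RT]. Cameron, Christensen, Sinclair, Smith, White and Wiggins gave the first nonamenable examples, the factors $(L^\infty(X)\rtimes SL_n(\mathbb Z))\,\bar\otimes\,R$ with $n\ge3$ [C+]. The best previous result is the recent solution of the conjecture.

**Theorem O** (OpenAI [O1]). *For every $\beta>0$ there is $\delta(\beta)>0$ with the following property. If $M,N\subseteq B(H)$ are von Neumann algebras containing $1_H$ and $d(M,N)<\delta(\beta)$, then $uMu^*=N$ for a unitary $u$ with $\|u-1\|<\beta$.*

This statement gives no rate, and it requires a common Hilbert space. Two kinds of results are known without a common Hilbert space.

* **Linear maps.** Von Neumann algebras are stable for the completely bounded Banach–Mazur distance [RR]. They are stable for the ordinary Banach–Mazur distance under a hypothesis of vanishing Hochschild cohomology [Ro], and this vanishing is proved in [O2]. These arguments start from a linear map.
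* **Nonlinear maps.** After partial results in [MV, AFT], it is shown in [U] that approximate \*-homomorphisms from a C\*-algebra $A$ into von Neumann algebras can always be corrected if and only if $A$ is nuclear. This excludes every II$_1$ factor.

For C\*-algebras, Choi and Christensen found arbitrarily close nonisomorphic pairs, which are nonseparable [CC]. The preprint [O3] gives close separable pairs that are not unitarily conjugate, but does not decide whether they are isomorphic.

### New results

An *$\varepsilon$-isometry* is any map $f:X_1\to Y_1$ such that
$$\big|\,\|f(x)-f(y)\|-\|x-y\|\,\big|\le\varepsilon\qquad(x,y\in X_1)$$
and every point of $Y_1$ is within $\varepsilon$ of some $f(x)$. One exists whenever the Gromov–Hausdorff distance satisfies $d_{GH}(X_1,Y_1)<\varepsilon/2$.

For C\*-algebras, an *$\varepsilon$-isomorphism* is an $\varepsilon$-isometry $f:A_1\to B_1$ such that
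$$\|f(xy)-f(x)f(y)\|,\qquad \|f(x^*)-f(x)^*\|,\qquad \|f(\lambda x)-\lambda f(x)\|$$
are at most $\varepsilon$ for $x,y\in A_1$ and $|\lambda|\le1$. The usual definition also requires approximate additivity, which we do not need.

An *$\mathbb R$-isometry* is a surjective real-linear isometry. We write $\|f-g\|_\infty$ for the uniform distance on the unit ball.

**Theorem A.** *There are universal constants $\varepsilon_0>0$ and $C$ with the following property. Let $M$ be a von Neumann algebra, $B$ a C\*-algebra, and $f:M_1\to B_1$ an $\varepsilon$-isometry with $0<\varepsilon\le\varepsilon_0$. Then there is an $\mathbb R$-isometry $T:M\to B$ with*
$$\|f-T\|_\infty\le C\varepsilon .$$
*If $f$ is an $\varepsilon$-isomorphism, $T$ can be chosen to be a \*-isomorphism.*

*In particular, if $d_{GH}(M_1,B_1)<\varepsilon_0/2$, then $B$ is a von Neumann algebra Jordan \*-isomorphic to $M$.*

The word "Jordan" is necessary, since $M$ and $M^{op}$ have the same unit ball.

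**Theorem B.** *Put $\delta_0=\delta(1/200)$. If $M,N\subseteq B(H)$ are von Neumann algebras containing $1_H$ and $d(M,N)<\delta_0$, there is a unitary $u$ with*
$$uMu^*=N,\qquad \|u-1\|\le \frac{d(M,N)}{10\,\delta_0}.$$

The linear rate is optimal, because $d(M,uMu^*)\le2\|u-1\|$.

The main step towards Theorem A holds for all C\*-algebras.

**Theorem C.** *There are universal constants $\varepsilon_1>0$ and $C$ with the following property. If $\phi:A_1\to B_1$ is an $\varepsilon$-isomorphism of C\*-algebras and $0<\varepsilon\le\varepsilon_1$, there are faithful nondegenerate representations $\pi$ of $A$ and $\rho$ of $B$ on one Hilbert space with $\|\pi-\rho\circ\phi\|_\infty\le C\varepsilon$.*

Finally, the von Neumann hypothesis in Theorem A cannot be replaced by separability.

**Theorem D.** *For every $\varepsilon>0$ there are separable unital C\*-algebras $A,B$ on a separable Hilbert space with $d(A,B)<\varepsilon$ that are not \*-isomorphic. They are not even isometric as real Banach spaces.*

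Theorem D disproves the abstract isomorphism form of the separable Kadison–Kastler conjecture. It also answers negatively the question on $\varepsilon$-isomorphisms recalled in [AFT, §7.1]. Its proof modifies the construction of [O3].

Theorems A and B use Theorem O as an input, and we do not reprove it. Theorems C and D do not use it. The constants in Theorem A come from compactness arguments and are not explicit.

*Remark.* Theorem A is false for Hilbert spaces. The Kalton–Peck type map $f(x)_j=x_j|x_j|^{i\varepsilon}$ (compare [KP]) is a $2\varepsilon$-isometry of the ball of $\ell^2$. Suppose a real-linear map is within $r$ of $f$. Evaluating at the vectors $e_j$, and averaging over the vectors $n^{-1/2}\sum_{j\le n}\pm e_j$, gives $|1-n^{-i\varepsilon/2}|\le2r$ for all $n$. Hence $r\ge1$.

## 2. Tools

Besides textbook operator algebra theory, we use the following results.

**(F1)** [Ma] A surjective isometry between the closed unit balls of two Banach spaces extends to an $\mathbb R$-isometry.

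**(F2)** [CDRV] An $\mathbb R$-isometry $T:A\to B$ of C\*-algebras preserves the triple product $\{x,y,z\}=\frac12(xy^*z+zy^*x)$.

If $A$ is unital, then $u=T(1)$ is an extreme point of $B_1$, so $B$ is unital. The identity $\{u,u,1\}=1$ shows that $u$ is unitary. Hence $u^*T$ is a *real Jordan \*-isomorphism*: a real-linear bijection preserving $1$, adjoints and $x\circ y=\frac12(xy+yx)$.

**(F3)** [He] A Jordan homomorphism from a ring onto a prime ring of characteristic different from $2$ and $3$ is multiplicative or anti-multiplicative. This applies to the image of an irreducible representation.

**(F4)** (Carlson) An entire function that is $O(e^{c|z|})$ for some $c<\pi$ and vanishes on $\mathbb Z$ is zero.

The letter $C$ denotes universal constants, which may change from line to line. We write $a\approx b$ for $\|a-b\|\le C\varepsilon$, and $\operatorname{Re}x=\frac12(x+x^*)$.

## 3. Proof of Theorem C

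Assume that $\varepsilon$ is below a sufficiently small universal constant. Since $\phi(0)\approx0$, we have $\|\phi(x)\|\approx\|x\|$.

Fix an irreducible representation $\rho:B\to B(K)$ and a unit vector $\eta\in K$. Put
$$\omega=\langle\rho(\cdot)\eta,\eta\rangle,\qquad \psi=\rho\circ\phi,\qquad c=\omega\circ\phi .$$
We construct a representation of $A$ on $K$ within $C\varepsilon$ of $\psi$.

### Step 1. A pure state close to $c$

We use the excision construction of [AAP]. By Kadison transitivity, there is a positive contraction $b_0\in B$ with $\rho(b_0)\eta=\eta$. Let $\mathcal L=\{b:\rho(b)\eta=0\}$, and let $(e_i)$ be a right approximate unit of this left ideal consisting of positive contractions. Put $b_i=b_0(1-e_i)$. Then $\|b_i\|=\omega(b_i)=1$.

Since $\omega$ is pure, $\ker\omega=\mathcal L+\mathcal L^*$. This space contains $b_0(b-\omega(b))b_0$, so
$$\lim_{i,j}\|b_i^*bb_j-\omega(b)b_i^*b_j\|=0\qquad(b\in B).$$
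Choose $a_i\in A_1$ with $\|\phi(a_i)-b_i\|\le\varepsilon$. Then $\|a_i\|\approx1$ and $c(a_i)\approx1$. For $x\in A_1$ we have $\phi(a_i^*xa_j)\approx b_i^*\phi(x)b_j$ and $\phi(c(x)a_i^*a_j)\approx c(x)b_i^*b_j$. As $\phi$ is an $\varepsilon$-isometry,
$$\limsup_{i,j}\|a_i^*xa_j-c(x)a_i^*a_j\|\le C\varepsilon\qquad(x\in A_1).\tag{1}$$

Choose states $s_i$ with $s_i(a_i^*a_i)=\|a_i\|^2$, and let $s\in A^*$ be a weak\* cluster point of the functionals $s_i(a_i^*\,\cdot\,a_i)$. Then $\|s\|\le1$, and (1) gives $s(x)\approx c(x)$ on $A_1$.

Let $a\in A^{**}$ be a weak\* cluster point of $(a_i)$. Since $s(a_i)\approx1$ for all $i$, we have $s(a)\approx1$, and so $\|a\|\approx1$. Taking limits in (1), one index at a time, gives
$$a^*xa\approx s(x)\,a^*a\qquad(x\in A_1).$$
Both sides are weak\* continuous in $x$, so this holds on the unit ball of $A^{**}$.

The spectral projection $p=1_{[1/2,1]}(|a^*|)$ is nonzero and has the form $p=ay$ with $\|y\|\le2$. Hence $pxp\approx s(x)p$ for all contractions $x\in A^{**}$. A nonzero proper subprojection of $p$ would have distance $1/2$ from $\mathbb Cp$. Thus $p$ is minimal, and $pxp=\sigma(x)p$ defines a pure state $\sigma$ of $A$. It satisfies $\sigma(x)\approx c(x)$ on $A_1$.

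### Step 2. A nonlinear intertwiner

Let $(\pi,H,\xi)$ be the irreducible GNS representation of $\sigma$. Applying Step 1 to $y^*x$ gives
$$\langle\pi(x)\xi,\pi(y)\xi\rangle\approx\langle\psi(x)\eta,\psi(y)\eta\rangle\qquad(x,y\in A_1).\tag{2}$$
By Kaplansky density, $\pi(A_1)\xi$ is dense in $H_1$ and $\rho(B_1)\eta$ is dense in $K_1$. In particular,
$$\sup_{y\in A_1}|\langle\theta,\psi(y)\eta\rangle|\ge(1-\varepsilon)\|\theta\|\qquad(\theta\in K).\tag{3}$$

For each unit vector $\zeta\in H$, choose $x_\zeta\in A_1$ with $\|\pi(x_\zeta)\xi-\zeta\|\le\varepsilon$. Define $F(t\zeta)=t\,\psi(x_\zeta)\eta$ for $t\ge0$. Then for all $\zeta\in H$ and $y\in A_1$ we have $\|F(\zeta)\|\le\|\zeta\|$ and
$$|\langle F(\zeta),\psi(y)\eta\rangle-\langle\zeta,\pi(y)\xi\rangle|\le C\varepsilon\|\zeta\|.\tag{4}$$
By (3) and (4),
$$\|F(\zeta+\zeta')-F(\zeta)-F(\zeta')\|\le C\varepsilon(\|\zeta\|+\|\zeta'\|).\tag{5}$$
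In particular $\|F(\zeta)-F(\zeta')\|\le\|\zeta-\zeta'\|+C\varepsilon$ on $H_1$. In the same way, (2)–(4) give, for $\zeta\in H_1$ and $x\in A_1$,
$$F(i\zeta)\approx iF(\zeta),\qquad \|F(\zeta)\|\approx\|\zeta\|,\qquad F(\pi(x)\xi)\approx\psi(x)\eta,\tag{6}$$
$$F(\pi(x)\zeta)\approx\psi(x)F(\zeta).\tag{7}$$
For (7), the computation is
$$\langle\psi(x)F(\zeta),\psi(y)\eta\rangle\approx\langle F(\zeta),\psi(x^*y)\eta\rangle\approx\langle\pi(x)\zeta,\pi(y)\xi\rangle\approx\langle F(\pi(x)\zeta),\psi(y)\eta\rangle .$$

### Step 3. Linearization

We first show that $F$ is close to a linear map on average. We then use (7) to obtain a uniform estimate. This follows the "test and self-correct" scheme of [BLR].

Let $E\subseteq H$ be a nonzero finite-dimensional subspace. Partition its unit sphere into finitely many Borel sets of diameter at most $\varepsilon$, and replace $F$ on each set by one of its values there. Extending by positive homogeneity gives a Borel map $F_E:E\to K$ with $\|F_E(\zeta)-F(\zeta)\|\le C\varepsilon\|\zeta\|$. It also satisfies (5).

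Let $g$ be a centred isotropic Gaussian vector in the real Euclidean space $E$, normalized by $\mathbb E\|g\|^2=1$. On $K$-valued functions that are square integrable for the law of $g$, consider the Mehler operator
$$Ph(z)=\mathbb E\,h\big((z+g)/\sqrt2\big).$$
It multiplies the Hermite component of degree $k$ by $2^{-k/2}$. By homogeneity and (5),
$$\|\sqrt2\,PF_E(z)-F_E(z)-\mathbb EF_E(g)\|\le C\varepsilon(\|z\|+1).$$

The operator $\sqrt2P-I-\mathbb E$ has eigenvalue $\sqrt2-2$ in degree $0$ and $2^{(1-k)/2}-1$ in degree $k\ge1$. These have modulus greater than $1/4$ except when $k=1$. Therefore the degree-one component $L$ of $F_E$, which is a real-linear map $E\to K$, satisfies $\mathbb E\|F_E(g)-Lg\|^2\le C\varepsilon^2$. The length and direction of $g$ are independent, so
$$\int_{\|z\|=1}\|F_E(z)-Lz\|^2\,dz\le C\varepsilon^2\tag{8}$$
for the normalized measure on the sphere. The constant does not depend on $E$.

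By Kaplansky density and compactness, there is a finite-valued Borel map $U\mapsto x_U$ from the unitary group of $E$ to $A_1$ with $\|\pi(x_U)|_E-U^{-1}\|\le\varepsilon$. Using Haar measure, define the real-linear map
$$V_E\zeta=\int\psi(x_U)\,LU\zeta\,dU\qquad(\zeta\in E).$$
For every unit vector $\zeta\in E$, the vector $U\zeta$ is uniformly distributed on the sphere. By (7), $\psi(x_U)F_E(U\zeta)\approx F(\pi(x_U)U\zeta)\approx F(\zeta)$ for every $U$. Together with (8), this gives
$$V_E\zeta\approx\int\psi(x_U)F_E(U\zeta)\,dU\approx F(\zeta).$$

Take a pointwise weak cluster point of the maps $V_E$ as $E$ increases. This is a real-linear map $V:H\to K$ with $V\zeta\approx F(\zeta)$ on $H_1$. By (6), we may replace $V$ by its complex-linear part $\zeta\mapsto\frac12(V\zeta-iV(i\zeta))$.

Again by (6), $V^*V\approx1$ and $V(H_1)$ is $C\varepsilon$-dense in $K_1$. So $V$ is invertible, and its polar part $W$ is a unitary with $W\approx V$. Now (7) gives
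$$W\pi(x)W^*\approx\psi(x)\qquad(x\in A_1).$$

Finally, take the direct sum over a separating family of irreducible representations of $B$. The resulting representation of $A$ preserves norms on $A_1$ up to $C\varepsilon$, so it is faithful. ∎

## 4. Qualitative rigidity

**Proposition 1.** *For every $\alpha>0$ there is $\varepsilon>0$ such that every $\varepsilon$-isomorphism $\phi:M_1\to B_1$, with $M$ a von Neumann algebra and $B$ a unital C\*-algebra, is within $\alpha$ of a \*-isomorphism.*

*Proof.* We may assume $\alpha<1/4$. By Theorem C, we can regard $M$ and $B$ as unital C\*-subalgebras of a C\*-algebra $\mathcal C$, with
$$\|\phi(x)-x\|\le\gamma\quad(x\in M_1),\qquad d(M,B)\le\gamma,\qquad \gamma=C\varepsilon\ge\varepsilon .$$
Their weak\* closures in $\mathcal C^{**}$ are $M^{**}$ and $B^{**}$. Kaplansky density and weak\* compactness give $d(M^{**},B^{**})\le\gamma$.

Take $\varepsilon$ so small that $\gamma<\min(\alpha/2,\delta(\alpha/4))$. Represent $\mathcal C^{**}$ as a von Neumann algebra. Theorem O gives a unitary $u$ with $uB^{**}u^*=M^{**}$ and $\|u-1\|<\alpha/4$.

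Since $M$ is a von Neumann algebra, its identity map extends to a \*-homomorphism $q:M^{**}\to M$. Then $\theta(b)=q(ubu^*)$ is a \*-homomorphism $B\to M$ with
$$\|\theta(\phi(x))-x\|\le\alpha\qquad(x\in M_1).$$
Its range is closed, so it is surjective by Riesz's lemma.

If $\|b\|=1$, choose $x\in M_1$ with $\|\phi(x)-b\|\le\varepsilon$. Then $\|\theta(b)\|\ge\|x\|-\alpha-\varepsilon\ge1-\gamma-\alpha-2\varepsilon>0$. So $\theta$ is injective, and $\|\theta^{-1}-\phi\|_\infty\le\alpha$. ∎

From now on, fix a free ultrafilter $\mathcal U$ on $\mathbb N$. "Almost all $n$" refers to $\mathcal U$. Ultraproducts are norm ultraproducts, and $[x_n]$ is the class of a bounded sequence. Contractions, projections and unitaries lift to sequences of the same kind. Ultraproducts were applied to linear almost isometries in [KR].

**Proposition 2.** *For every $\alpha>0$ there is $\varepsilon>0$ such that every $\varepsilon$-isometry $M_1\to B_1$, with $M$ a von Neumann algebra and $B$ a C\*-algebra, is within $\alpha$ of an $\mathbb R$-isometry.*

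*Proof.* Otherwise there are $\frac1n$-isometries $f_n:(M_n)_1\to(B_n)_1$, none within $\alpha$ of an $\mathbb R$-isometry. They induce a surjective isometry between the unit balls of the ultraproducts $\mathbf M$ and $\mathbf B$. By (F1), it extends to an $\mathbb R$-isometry $T$.

By (F2), $\mathbf B$ is unital. Lift its unit to projections $p_n$. Whenever $p_n$ is not a unit of $B_n$, it annihilates an element of norm one. So $p_n$ is a unit for almost all $n$. Lift $T(1)$ to unitaries $u_n$ and replace $f_n$ by $u_n^*f_n$. Then $S=T^{-1}$ is a real Jordan \*-isomorphism.

Let $I$ and $I'$ be the closed ideals of $\mathbf M$ generated, respectively, by the elements
$$S(ab)-S(a)S(b)\qquad\text{and}\qquad S(ab)-S(b)S(a).$$
By (F3), every irreducible representation of $\mathbf M$ kills $I$ or $I'$, so $I\cap I'=0$. It kills both exactly when it is one-dimensional.

Let $z_nM_n$ be the largest abelian direct summand of $M_n$, and put $z=[z_n]$. By the type decomposition, $(1-z_n)M_n$ receives a unital \*-homomorphism from $M_2(\mathbb C)\oplus M_3(\mathbb C)$. The same then holds for $(1-z)\mathbf M$, which therefore has no characters. Thus an irreducible representation is one-dimensional exactly when it kills $1-z$. It follows that $I\oplus I'=(1-z)\mathbf M$.

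Hence $I=c\mathbf M$ for a central projection $c$. The map $(1-c)S$ is multiplicative, and $cS$ is anti-multiplicative.

Lift $c$ to projections $c_n$. Almost all of them are central, because a noncentral $c_n$ admits an element of norm one in $c_nM_n(1-c_n)$. Reverse the multiplication on $c_nM_n$. Now $S$ is multiplicative.

The element $S(i1)$ is then central, skew-adjoint and of square $-1$. So it equals $i(2e-1)$ for a central projection $e$. Lift $e$ to central projections $e_n$, and conjugate the complex structure on $(1-e_n)M_n$.

After these two changes, each $M_n$ is still a von Neumann algebra with the same underlying real Banach space, and $T$ is a \*-isomorphism. Hence $f_n$ is an $\varepsilon_n$-isomorphism with $\lim_{\mathcal U}\varepsilon_n=0$. Indeed, sequences witnessing the contrary would violate one of the identities satisfied by $T$. This contradicts Proposition 1. ∎

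## 5. Proof of Theorem A

We need two lemmas.

**Lemma 3.** *Let $L$ be a real-linear operator on a C\*-algebra with $\|L\|<1/2$. If $e^L$ is an isometry, then so is $e^{tL}$ for every real $t$.*

*Proof.* For a bounded real-linear functional $\chi$, consider
$$t\mapsto\chi\big(e^{-tL}\{e^{tL}a,e^{tL}b,e^{tL}c\}-\{a,b,c\}\big).$$
Its power series defines an entire function that is $O(e^{4\|L\||t|})$. It vanishes on $\mathbb Z$ by (F2), so it is zero by (F4). Thus $e^{tL}$ preserves triple products.

Iterating the identity $\|\{a,a,a\}\|=\|a\|^3$ gives $\|e^{tL}a\|^{3^k}\le\|e^{tL}\|\,\|a\|^{3^k}$ for all $k$. So $e^{tL}$ is contractive, and so is its inverse $e^{-tL}$. ∎

**Lemma 4.** *Let $M$ be a von Neumann algebra, and let $x,z\in M_1$ with $\|x-z\|\le1/8$. Then $\|x-z\|\le36\gamma$, where*
$$\gamma=\sup_{\|y\|\le7/8}\big|\,\|x-y\|-\|z-y\|\,\big|.$$

*Proof.* Put $\Delta=z-x$. If $\|x-c\|\le3/4$, testing with $y=x-c$ and $y=z-c$ gives
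$$\|c\pm\Delta\|\le\|c\|+\gamma.\tag{9}$$
By the comparison theorem, $x=w|x|$ for a partial isometry $w$ such that $ew^*w=e$ and $(1-e)ww^*=1-e$ for some central projection $e$. We have $\|x-w/2\|\le1/2$.

Let $a$ be a unitary with $\|a-1\|\le1/2$. Then (9) applies to $c=aw/2$. Multiplying by $ew^*a^*$ gives $\|e/2\pm ew^*a^*\Delta\|\le1/2+\gamma$, so
$$\|\operatorname{Re}(ew^*a^*\Delta)\|\le\gamma .$$

If $h=h^*$ and $\|h\|\le1/4$, then $ih=\frac12(a-a^*)$ for $a=e^{i\arcsin h}$. If $0\le k\le1/8$, then $k=1-\frac12(a+a^*)$ for $a=e^{i\arccos(1-k)}$. In both cases $\|a-1\|\le1/2$. So every contraction is a real linear combination of such unitaries, with the absolute values of the coefficients summing to at most $4+16+16=36$. Therefore
$$\|\operatorname{Re}(ew^*b^*\Delta)\|\le36\gamma\|b\|\qquad(b\in M).$$
Taking $b=\Delta w^*$ gives $\|e\Delta\|^2\le36\gamma\|\Delta\|$. The same argument for $x^*,z^*,w^*$ gives this bound for $(1-e)\Delta$. ∎

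Suppose the first assertion of Theorem A is false. Then there are $\varepsilon_n$-isometries $f_n$, with $0<\varepsilon_n\le1/n$, whose distance $r_n$ from the set of $\mathbb R$-isometries is at least $n\varepsilon_n$. By Proposition 2, $r_n\to0$.

After discarding finitely many $n$ and composing with $\mathbb R$-isometries, we may assume that $f_n$ maps $(M_n)_1$ to itself and
$$r_n\le s_n:=\|f_n-\mathrm{id}\|_\infty\le2r_n .$$
Write $f_n=\mathrm{id}+s_nv_n$. Then
$$\|v_n\|_\infty\le1,\qquad s_n\to0,\qquad \varepsilon_n/s_n\to0 .$$
Let $\mathbf M$ be the ultraproduct of the $M_n$, and let $\Omega$ be its open unit ball. We shall find $\mathbb R$-isometries at distance $o(s_n)$ from $f_n$.

### Step 1. A limiting vector field

Let $x=[x_n]$ and $y=[y_n]$ be points of $\Omega$, represented by contractions. Suppose $x-y=tu$ with $t>0$ and $u$ unitary. We claim that
$$\operatorname{Re}\big(u^*[v_n(x_n)-v_n(y_n)]\big)=0.\tag{10}$$

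First, any sequence $d_n$ representing $tu$ can be written, for almost all $n$, as
$$d_n=\tau_n(w_n^++w_n^-),\qquad \tau_n=\|d_n\|/2,$$
with unitaries $w_n^\pm$ satisfying $[w_n^\pm]=u$. To see this, note that $d_n$ is invertible for almost all $n$. Write $d_n=w_n|d_n|$, put $a_n=|d_n|/\|d_n\|$, and take $w_n^\pm=w_n\big(a_n\pm i\sqrt{1-a_n^2}\big)$.

*Upper bound.* Suppose $p,q\in(M_n)_1$ and $p-q=\tau w$, with $\tau>0$ and $w$ unitary. Then $\|f_n(p)-f_n(q)\|\le\tau+\varepsilon_n$, which gives
$$\operatorname{Re}w^*(v_n(p)-v_n(q))\le\varepsilon_n/s_n .$$
Decompose $d_n=x_n-y_n$ as above, and put $z_n=y_n+\tau_nw_n^-$. This sequence represents $(x+y)/2$, so $z_n$ is a contraction for almost all $n$. Apply the inequality to $(x_n,z_n)$ and $(z_n,y_n)$, pass to $\mathbf M$, and add. This gives "$\le$" in (10).

*Lower bound.* Suppose instead that $\|f_n(p)-f_n(q)-\tau w\|\le\varepsilon_n$. Then $\|p-q\|\le\tau+2\varepsilon_n$ and $\operatorname{Re}w^*(f_n(p)-f_n(q))\ge\tau-\varepsilon_n$. Hence
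$$\operatorname{Re}w^*(v_n(p)-v_n(q))\ge-3\varepsilon_n/s_n .$$
Decompose $d_n=f_n(x_n)-f_n(y_n)$, which also represents $tu$. For almost all $n$, the element $f_n(y_n)+\tau_nw_n^-$ is a contraction, so it is within $\varepsilon_n$ of some $f_n(z_n)$. Applying the inequality to $(x_n,z_n)$ and $(z_n,y_n)$ gives "$\ge$" in (10).

Now apply (10) with $u=1$ and $u=i1$ to two representatives of the same $x\in\Omega$, keeping the representative of $y=x-tu$ fixed. This shows that
$$v([x_n])=[v_n(x_n)]$$
is a well-defined map $\Omega\to\mathbf M$, bounded by $1$.

### Step 2. The field is linear

Fix $x\in\Omega$, a unitary $u$ and a state $\sigma$ of $\mathbf M$. On the open set of $\lambda\in\mathbb C$ with $x+\lambda u\in\Omega$, put
$$h(\lambda)=\sigma\big(u^*(v(x+\lambda u)-v(x))\big).$$
By (10),
$$\operatorname{Re}\big(\overline{(\lambda-\mu)}\,(h(\lambda)-h(\mu))\big)=0 .$$
Taking $\mu=0$ shows that $h(\lambda)=i\beta(\lambda)\lambda$ with $\beta(\lambda)$ real. The identity then becomes $(\beta(\lambda)-\beta(\mu))\operatorname{Im}(\bar\lambda\mu)=0$, so $\beta$ is constant away from $0$. States separate points, so $\lambda\mapsto v(x+\lambda u)$ is complex affine.

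For unitaries $u_1,\dots,u_4$, the map $(\lambda_j)\mapsto v(x+\sum\lambda_ju_j)$ is therefore separately affine near $0$, and hence a polynomial there. Every element of $\mathbf M$ is a linear combination of four unitaries. So $v$ is holomorphic on every complex line, and being bounded, it is holomorphic.

Its second derivative $Q$ at any point is a symmetric complex-bilinear map with $Q(u,u)=0$ for all unitaries $u$. For self-adjoint $a$, expand $Q(e^{ita},e^{ita})=0$ in $t$. The first and second order terms give
$$Q(1,a)=0,\qquad Q(a,a)+Q(1,a^2)=0 .$$
So $Q(a,a)=0$ for all self-adjoint $a$, and $Q=0$ by polarization. Thus $v$ is affine.

Every point of $(M_n)_1$ is within $1+2\varepsilon_n$ of $f_n(0)$, which forces $\|f_n(0)\|\le2\varepsilon_n$. So $v(0)=0$. We conclude that there is a linear operator $\Lambda$ on $\mathbf M$ with $\|\Lambda\|\le1$ and
$$[v_n(y_n)]=\Lambda[y_n]\qquad\text{whenever }\sup_n\|y_n\|<1.\tag{11}$$

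### Step 3. Integrating the field

Put $t_0=1/10$. Let $\|x_n\|\le1/2$, and define, using iterates of $f_n$,
$$x(t)=\big[f_n^{\lfloor t/s_n\rfloor}(x_n)\big]\qquad(0\le t\le t_0).$$
Each iteration moves a point by at most $s_n$. So all the iterates involved have norm at most $3/5$, and $x(t)$ is $1$-Lipschitz.

For $0\le t<t+h\le t_0$, the difference $x(t+h)-x(t)$ is represented by
$$s_n\sum_j v_n(f_n^j(x_n)),\qquad \lfloor t/s_n\rfloor\le j<\lfloor(t+h)/s_n\rfloor .$$
For each $n$, choose the summand farthest from the first one. By (11), the limit of this largest distance is at most $h$. Hence
$$\|x(t+h)-x(t)-h\Lambda x(t)\|\le h^2 .$$
So $x'=\Lambda x$, and $x(t_0)=e^{t_0\Lambda}x(0)$.

Put $k_n=\lfloor t_0/s_n\rfloor$. By induction, $f_n^{k_n}$ is a $2k_n\varepsilon_n$-isometry, and $k_n\varepsilon_n\to0$. Proposition 2 gives $\mathbb R$-isometries $R_n$ of $M_n$ with $\|f_n^{k_n}-R_n\|_\infty\to0$. The operator on $\mathbf M$ induced by $(R_n)$ is therefore $e^{t_0\Lambda}$. In particular,
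$$\lim_{\mathcal U}\|R_n-\mathrm{id}\|\le e^{1/10}-1<1/8 .$$

For almost all $n$, the power series $L_n=\log R_n$ converges and $\|L_n\|<1/7$. The sequence $(L_n)$ induces $t_0\Lambda$. By Lemma 3,
$$S_n=\exp(s_nL_n/t_0)$$
is an $\mathbb R$-isometry. Since $S_n=\mathrm{id}+s_nL_n/t_0+O(s_n^2)$, equation (11) shows that
$$\beta_n:=\sup_{\|y\|\le7/8}\|f_n(y)-S_ny\|\qquad\text{satisfies}\qquad\lim_{\mathcal U}\beta_n/s_n=0 .$$

### Step 4. The contradiction

Let $x\in(M_n)_1$ and $z=S_n^{-1}f_n(x)$. For $\|y\|\le7/8$ we have $\|z-y\|=\|f_n(x)-S_ny\|$, so
$$\big|\,\|z-y\|-\|x-y\|\,\big|\le\varepsilon_n+\beta_n .$$
Also $\|z-x\|=O(s_n)$, uniformly in $x$. Lemma 4 gives, for almost all $n$,
$$s_n/2\le r_n\le\|f_n-S_n\|_\infty\le36(\varepsilon_n+\beta_n).$$
Dividing by $s_n$ and taking the limit gives $1/2\le0$. This proves the first assertion of Theorem A.

### The remaining assertions

Let $T$ be the $\mathbb R$-isometry just obtained. Put $u=T(1)$ and $J=u^*T$. Complexifying the restriction of $J$ to self-adjoint elements gives a complex-linear Jordan \*-isomorphism $M\to B$. Such a map is isometric, so $B$ is a dual space. By Sakai's theorem, $B$ is a von Neumann algebra.

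Suppose now that $f$ is an $\varepsilon$-isomorphism. Then $u^2\approx u$, so $u\approx1$ and $\|J-f\|_\infty\le C\varepsilon$. Decrease $\varepsilon_0$ if necessary. The element $J(i1)$ is skew-adjoint, has square $-1$, and is close to $i1$. So it equals $i1$, and $J(ix)=J(i1)\circ J(x)=iJ(x)$.

Let $\rho$ be an irreducible representation of $B$. By (F3), $\rho J$ is multiplicative or anti-multiplicative. In the second case, the relation $J(xy)\approx J(x)J(y)$ shows that all elements of $\rho(B_1)$ commute up to $C\varepsilon$. By Kaplansky density, $\rho$ is then one-dimensional. So $\rho J$ is multiplicative in either case, and $J$ is a \*-isomorphism. ∎

## 6. Proof of Theorem B

We magnify a conjugating unitary by taking powers, in the spirit of Gleason's estimates for groups without small subgroups.

Put $\beta=1/200$ and $d=d(M,N)$. We may assume $d>0$. Theorem O gives $N=e^{ih}Me^{-ih}$ with $h=h^*$ and $\|h\|\le1/100$. We show that if $\|h\|>d/(10\delta_0)$, then $h$ can be replaced by some $h'$ with $\|h'\|\le\|h\|/2$. Finitely many repetitions then prove the theorem.

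Let $n=\lfloor1/(10\|h\|)\rfloor$, so that $n\ge1/(20\|h\|)$. The triangle inequality and unitary invariance of the distance give
$$d(M,e^{inh}Me^{-inh})\le nd<\delta_0 .$$
By Theorem O, there is a unitary $v$ with $\|v-1\|<\beta$ such that $w=v^*e^{inh}$ normalizes $M$.

Both $w$ and $e^{inh}$ lie in the ball of radius $1/8$ about $1$, where the logarithm series is $2$-Lipschitz. Hence $w=e^{ik}$ with
$$k=k^*,\qquad\|k\|<1/7,\qquad\|k-nh\|\le2\beta .$$
The operator $\operatorname{ad}(ik)=\log\operatorname{Ad}w$ is a norm-convergent power series in $\operatorname{Ad}w-\mathrm{id}$, so it preserves $M$. Thus $e^{itk}$ normalizes $M$ for every real $t$.

The unitary $u'=e^{ih}e^{-ik/n}$ therefore conjugates $M$ onto $N$, and
$$\|u'-1\|\le\|h-k/n\|\le2\beta/n\le40\beta\|h\| .$$
So $u'=e^{ih'}$ with $h'$ self-adjoint and $\|h'\|\le80\beta\|h\|<\|h\|/2$. ∎

## 7. Proof of Theorem D

The close subalgebras, the tensor norm computation and the algebras of convergent sequences below come from [O3]. That paper uses the Pytlik–Szwarc deformation [PS, BOT]. The new point is to choose the ambient algebra so that one inclusion is a nuclear map and the other is not. This property is preserved by abstract isomorphisms.

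### Two close representations

Let $G$ be the free group on $s_1,s_2,\dots$. Let $\lambda$ and $\varrho$ be its left and right regular representations on $K=\ell^2(G)$. Fix $0<\kappa<1/2$.

Let $R_j$ be the rotation through the angle $\kappa$ of $\operatorname{span}\{\delta_e,\delta_{s_j}\}$ with $\langle R_j\delta_{s_j},\delta_e\rangle=\sin\kappa$, extended by the identity. Define a unitary representation of $G$ by $\pi(s_j)=R_j\lambda(s_j)$. We claim that
$$\langle\pi(s_j)\delta_e,\delta_e\rangle=\sin\kappa,\qquad\sup_{g\in G}\|\pi(g)-\lambda(g)\|\le4\kappa.\tag{12}$$

The first statement is clear. For the second, let $e=g_0,g_1,\dots,g_l=g$ be the initial segments of a reduced word. Let $p_k$ be the projection onto $\operatorname{span}\{\delta_{g_{k-1}},\delta_{g_k}\}$. Then $\pi(g)\lambda(g)^*=U_1\cdots U_l$, where $U_k-1=p_k(U_k-1)p_k$ has norm at most $\kappa$.

For a unit vector $\zeta$, put $\zeta_k=(U_k-1)U_{k+1}\cdots U_l\zeta$ and $\zeta_{l+1}=0$. We have $U_{k+1}\cdots U_l\zeta=\zeta+\sum_{j>k}\zeta_j$, and $p_jp_k=0$ when $|j-k|\ge2$. So
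$$\|\zeta_k\|\le\kappa(\|p_k\zeta\|+\|\zeta_{k+1}\|).$$
Since $\sum\|p_k\zeta\|^2\le2$, it follows that $(\sum\|\zeta_k\|^2)^{1/2}\le2\sqrt2\kappa$. Separating even and odd indices gives $\|\sum\zeta_k\|\le4\kappa$. This proves (12).

### A nuclear inclusion close to a non-nuclear one

In the factor $\mathcal F=\lambda(G)''\,\bar\otimes\,B(K)$, consider
$$P=C^*(\lambda(g)\otimes\lambda(g):g\in G),\qquad Q=C^*(\lambda(g)\otimes\pi(g):g\in G).$$
The unitary $\delta_g\otimes\zeta\mapsto\delta_g\otimes\pi(g)\lambda(g)^*\zeta$ conjugates $P$ onto $Q$ and is within $4\kappa$ of $1$. So $d(P,Q)\le8\kappa$.

*The inclusion $P\to\mathcal F$ is nuclear.* Let $e_{gg}$ be the projection onto $\mathbb C\delta_g$. The unitary $V=\sum_g\lambda(g)\otimes e_{gg}$ belongs to $\mathcal F$, and $P=V(1\otimes C_r^*(G))V^*$. Free groups are exact, which means that the inclusion $C_r^*(G)\to B(K)$ is nuclear [BO, §5.1]. Composing with the map $x\mapsto V(1\otimes x)V^*$ from $B(K)$ to $\mathcal F$ proves the assertion.

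*The inclusion $Q\to\mathcal F$ is not nuclear.* If it were, the product map $Q\odot\mathcal F'\to B(K\otimes K)$ would be contractive for the minimal tensor norm [BO, §3.8]. Take $q_j=\lambda(s_j)\otimes\pi(s_j)$ and $y_j=\varrho(s_j)\otimes1$. Testing on $\delta_e\otimes\delta_e$, and then using Fell absorption and the standard norm estimate for free generators, we would get
$$m\sin\kappa\le\Big\|\sum_{j=1}^mq_jy_j\Big\|\le\Big\|\sum_{j=1}^mq_j\otimes y_j\Big\|_{\min}=\Big\|\sum_{j=1}^m\lambda(s_j)\Big\|\le2\sqrt m .$$
This fails for large $m$.

Since $P$ is separable, a sequence of completely positive factorizations through matrix algebras witnesses the nuclearity of $P\to\mathcal F$. Let $D\subseteq\mathcal F$ be a separable, weakly dense C\*-subalgebra containing $P$, $Q$ and the images of these matrix algebras. Then $\iota:P\to D$ is nuclear and $Q\to D$ is not. Being weakly dense in a factor, $D$ is prime and has trivial centre.

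### The algebras

For $X\in\{P,Q\}$, let $\mathcal E(X)$ be the C\*-algebra of sequences in $D$ that converge in norm to an element of $X$. It is separable and unital, and it acts diagonally on $\bigoplus_n(K\otimes K)$. Replacing a distant tail of a sequence by a suitable constant shows that
$$d(\mathcal E(P),\mathcal E(Q))\le d(P,Q)\le8\kappa .$$
The minimal central projections of either algebra are the coordinate projections.

Suppose the two algebras are isometric as real Banach spaces. By (F2), there is a real Jordan \*-isomorphism $J:\mathcal E(Q)\to\mathcal E(P)$. It preserves projections and their order. It also preserves centrality, since a projection $p$ is central exactly when $\{p,x,1-p\}=0$ for all $x$. Hence
$$J(x)_n=\alpha_n(x_{\nu(n)})$$
for a permutation $\nu$ of $\mathbb N$ and real Jordan \*-automorphisms $\alpha_n$ of $D$. Applying $J$ to constant sequences shows that $\alpha_n(q)$ converges to an element of $P$ for every $q\in Q$.

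By (F3), each $\alpha_n$ is multiplicative or anti-multiplicative. As the centre of $D$ is trivial, each is linear or conjugate-linear. Pass to a subsequence on which these types are constant. In the conjugate-linear case, replace $\alpha_n$ by $\alpha_n(\cdot)^*$. The $\alpha_n$ are now all \*-automorphisms or all \*-anti-automorphisms. Correspondingly,
$$\theta=\lim_n\alpha_n|_Q:Q\to P$$
is a \*-homomorphism or a \*-anti-homomorphism.

Each map $\alpha_n^{-1}\circ\iota\circ\theta:Q\to D$ is nuclear. In the anti-multiplicative case, this follows by viewing it as a composition of \*-homomorphisms $Q\to P^{op}\to D^{op}\to D$, whose middle map is nuclear. Finally,
$$\|\alpha_n^{-1}(\theta(q))-q\|=\|\theta(q)-\alpha_n(q)\|\to0\qquad(q\in Q).$$
So the inclusion $Q\to D$ is a pointwise norm limit of unital nuclear maps, and is therefore nuclear. This is a contradiction. Taking $8\kappa<\varepsilon$ proves Theorem D. ∎
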